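\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remarks}[lemma]{Remarks}
\renewcommand{\labelenumi}{(\roman{enumi})}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Char}{char}
\newcommand{\R}{\mathrm{R}}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\red}{\mathrm{red}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\al}{\boldsymbol{\alpha}_2}
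\newcommand{\hG}{\widehat G}
\newcommand{\hC}{\widehat C}
\newcommand{\hO}{\widehat\Omega}
\newcommand{\sU}{\mathsf U}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sW}{\mathsf W}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sN}{\mathsf N}
\newcommand{\sA}{\mathsf A}
\title{A construction of pseudo-reductive groups beyond minimal type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct and classify all pseudo-split absolutely pseudo-simple groups with root system $BC_n$, with no assumption of minimal type. More generally, we show that every pseudo-semisimple group has a universal pseudo-semisimple central extension, and we describe its Cartan subgroups explicitly. This gives a structure theorem for all pseudo-reductive groups over all fields.
\end{abstract}
\maketitle

\section{Introduction}
Let $k$ be a field and $H$ a pseudo-reductive $k$-group, so that $H$ is smooth, connected and affine with trivial $k$-unipotent radical. The structure theorem of Conrad and Prasad \cite[Thm.~9.2.1]{CP16} describes $H$, up to knowledge of the commutative pseudo-reductive groups, provided that $H$ is \emph{locally of minimal type}. This proviso is automatic unless $\Char(k)=2$ and $[k:k^2]\geq 4$. Over such fields it can fail, as the examples in \cite[App.~B]{CP16} show, and the groups for which it fails have been the remaining obstacle to a full classification; see the discussion in \cite{BS24}. In particular, the pseudo-split absolutely pseudo-simple groups with root system $BC_n$ are classified in \cite[Thm.~9.8.6]{CGP15}, and constructed afresh by Bate, R\"ohrle, Sercombe and Stewart in \cite{BRSS24}, only under the assumption that they are of minimal type.

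In this paper we remove both hypotheses. For each simply connected pseudo-semisimple group $G$ of minimal type we construct a central extension $\hG\to G$, with unipotent kernel $\Pi(G)$, which is universal among pseudo-semisimple central extensions. \emph{Every} pseudo-reductive group is obtained from one of the groups $\hG$ by changing a Cartan subgroup (Theorem \ref{structure}). In type $BC_n$ we obtain a list without repetitions: the pseudo-split absolutely pseudo-simple groups are the quotients $\hG/S$, where $G$ is one of the groups of \cite{BRSS24} and $S$ is a subgroup of $\Pi(G)$ such that $(\Pi(G)/S)(k_s)$ is finite (Theorem \ref{BCn}). As in \cite{CP16}, the commutative pseudo-reductive groups are taken as given.

The paper is arranged as follows.

In Section \ref{setup} we collect some generalities on central extensions and recall what we need about groups of minimal type. The only classification result used in the construction is that in rank $1$.

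In Section \ref{defn} we define $\hG$. Its Cartan subgroup is a product over the simple roots, and each factor is built from a unipotent group cut out by explicit equations in spaces of matrices. Gaussian elimination gives a rational parametrisation of this unipotent group, from which the universal property follows. We then pass from the Cartan subgroup to the whole group. At this step, unlike \cite{BRSS24}, we use Weil's theorem on birational group laws; this allows all root systems to be treated at once.

In Section \ref{class} we deduce the classification theorems. Lastly, in Section \ref{calc} we reduce the calculation of $\Pi(G)$ to linear algebra. We determine $\Pi(G)$ for every $G$ of type $BC_n$ when $[k:k^2]\leq4$, and we exhibit groups $G$ for which the groups $\hG/S$ are parametrised by Grassmannians.

\section{Set-up}\label{setup}
A $k$-group is an affine $k$-group scheme of finite type; subgroups, kernels and intersections are scheme-theoretic. A \emph{variety} is a smooth geometrically connected $k$-scheme of finite type. We write $k_s$ for a separable closure of $k$, $\underline V$ for the vector group of a vector space $V$, and ${}^gx=gxg^{-1}$. A pseudo-reductive group $G$ is \emph{pseudo-semisimple} if $G=\D(G)$, and is then \emph{simply connected} if $G_{\bar k}/\RR_u(G_{\bar k})$ is. It is \emph{pseudo-split} if it has a split maximal torus.

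Two standard facts are used without comment. A generically multiplicative rational map between smooth connected groups extends to a homomorphism. Weil restriction of affine schemes across a finite field extension preserves kernels, open immersions, smooth surjections and varieties \cite[\S A.5]{CGP15}.

\subsection{Coverings}
\begin{defn}
A commutative $k$-group $Z$ is \emph{thin} if it has no non-trivial smooth connected $k$-subgroup. A \emph{covering} of a pseudo-semisimple group $G$ is a central extension $E\to G$ with $E$ pseudo-semisimple. A covering $G'\to G$ is \emph{universal} if for every covering $E\to G$ there is a unique homomorphism $G'\to E$ over $G$.
\end{defn}

The closure of $Z(k_s)$ descends to the largest smooth $k$-subgroup of $Z$ \cite[Lem.~C.4.1]{CGP15}, so $Z$ is thin if and only if $Z(k_s)$ is finite. The following principle is familiar from the proof of \cite[Prop.~5.1.3]{CGP15}.

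\begin{lemma}\label{rigid}
A rational map from a variety to a thin group $Z$ is constant, with value in $Z(k)$.
\end{lemma}
\begin{proof}
Over $k_s$ the domain of definition is integral, its rational points are dense, and they have finitely many images. So the map factors through one point of $Z(k_s)$, which is Galois-invariant.
\end{proof}

\begin{lemma}\label{cover}
Let $G$ be pseudo-semisimple.
\begin{enumerate}
\item Let $E$ be a smooth connected central extension of $G$ by $Z$. If $Z$ is thin then $E$ is pseudo-reductive. If $E$ is pseudo-semisimple then $Z$ is thin.
\item A composite of coverings is a covering.
\item Let $G'\to G$ be a covering, and suppose every covering of $G'$ is an isomorphism. Then $G'\to G$ is universal, and for each covering $E\to G$ the map $G'\to E$ is a covering.
\end{enumerate}
\end{lemma}
\begin{proof}
(i). The group $\RR_{u,k}(E)$ lies in $Z$, which gives the first claim. For the second, a perfect group has no non-trivial central torus, so a smooth connected subgroup of $Z$ is unipotent and lies in $\RR_{u,k}(E)$.

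(ii). Let $E\to E'\to G$ be coverings and let $z$ be an $R$-point of the kernel of the composite, for a $k$-algebra $R$. Then $g\mapsto[g,z]$ is a homomorphism from $E_R$ to the commutative group $\ker(E\to E')_R$. It is trivial because $E$ is perfect.

(iii). Put $P=G'\times_GE$, a central extension of $G'$ by a thin group. The commutator morphism of $P$ factors through the variety $G'\times G'$, so its image generates a smooth connected subgroup $P'$. This subgroup maps onto $\D(G')=G'$, and is therefore perfect. By (i), $P'\to G'$ is a covering, hence an isomorphism. This gives a homomorphism $G'\to E$ over $G$, which is unique by Lemma \ref{rigid}. Its kernel is central, and its image contains $\D(E)=E$.
\end{proof}

\subsection{Groups of minimal type}\label{mintype}
Let $G$ be pseudo-reductive, with Cartan subgroup $C$; recall that $C$ is commutative. Let $K/k$ be the minimal field of definition of $\RR_u(G_{\bar k})$ and let $i_G:G\to\R_{K/k}(G_K^\red)$ be the natural map. Put $\CC_G=C\cap\ker i_G$. One says that $G$ is of \emph{minimal type} if $\CC_G=1$. We use the following results.
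\begin{itemize}
\item[(M1)] The subgroup $\CC_G$ is central and unipotent, and $G/\CC_G$ is pseudo-reductive of minimal type \cite[Prop.~9.4.2, Cor.~9.4.3]{CGP15}.
\item[(M2)] Every pseudo-semisimple group has a simply connected covering, namely its universal smooth $k$-tame central extension \cite[Thm.~5.1.3]{CP16}.
\end{itemize}
A central unipotent subgroup of $G$ lies in $C$ and has trivial image in $G_K^\red$. Hence $\CC_G$ is the largest central unipotent subgroup of $G$, and $G/\CC_G$ has the same geometric reductive quotient as $G$.

Now let $G$ be pseudo-split and pseudo-semisimple, with split maximal torus $T$ and $C=C_G(T)$. Fix a base $\Delta$ of the root system. For $a\in\Delta$ let $U_{\pm a}$ be the root groups, which contain $U_{\pm2a}$ if $2a$ is a root. Put $G_a=\langle U_a,U_{-a}\rangle$ and $C_a=C\cap G_a$. Let $U^{\pm}$ be generated by the positive, respectively negative, root groups, and let $\Omega=U^-\times C\times U^+$ be the big cell of $G$.

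Suppose $p:E\to G$ is a smooth connected central extension with thin kernel. Then $T$ is the image of a unique maximal torus of $E$, which is split and has centraliser $C_E=p^{-1}(C)$. Moreover $p$ identifies the root groups of $E$ with those of $G$; see \cite[Cor.~2.1.9, Prop.~2.2.12]{CGP15}. Thus
\begin{equation}\label{cell}
p^{-1}(\Omega)=U^-\times C_E\times U^+ .
\end{equation}

\subsection{Subgroups of rank $1$}\label{rankone}
In this subsection and in Section \ref{defn}, $G$ is pseudo-split, pseudo-semisimple, simply connected and of minimal type.

\begin{lemma}\label{Ga}
Each $G_a$ is pseudo-split, absolutely pseudo-simple, simply connected and of minimal type. The product map $\prod_{a\in\Delta}C_a\to C$ has trivial kernel.
\end{lemma}
\begin{proof}
The group $G_a$ is the derived group of the centraliser of $(\ker a)^\circ_\red$. It is pseudo-split and absolutely pseudo-simple, with Cartan subgroup $C_a$ \cite[Prop.~3.4.1]{CGP15}. Geometric reductive quotients are compatible with torus centralisers and derived groups \cite[Prop.~A.4.8]{CGP15}. So that of $G_a$ is the copy of $\SL_2$ in $G^\red_K$ with roots $\pm a$ or $\pm2a$. If $T_a$ denotes its diagonal torus, then $T_K=\prod_aT_a$. Now $i_G$ is injective on $C$ and takes $C_a$ into $\R_{K/k}(T_a)$, which proves the second claim. A central unipotent subgroup of $G_a$ has trivial image in $\SL_2$, so it lies in $C\cap\ker i_G=1$.
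\end{proof}

In characteristic $2$ the groups $G_a$ are described by data as in \cite[Defn.~3.1]{BRSS24}, except that we allow $V^{(2)}=0$.

\begin{defn}\label{datum}
Let $\Char(k)=2$. A \emph{datum} $(K/k,V^{(2)},V')$ consists of a finite purely inseparable extension $K/k$, a subspace $V'\subseteq K$ over $F:=kK^2$ with $1\in V'$, and a finite-dimensional $K^2$-subspace $V^{(2)}\subseteq K$ with $V^{(2)}\cap V'=0$. Choose a $K^2$-basis $q_1,\dots,q_m$ of $V^{(2)}$ and an $F$-basis $e_1=1,e_2,\dots,e_r$ of $V'$. Define an $F$-group and a homomorphism by
\[
\sU=\R_{K/F}(\Ga)^m\times\Ga^r,\qquad f:\sU\to\R_{K/F}(\Ga);\quad f(x,z)=\sum_iq_ix_i^2+\sum_se_sz_s .
\]
Let $\sY\subset\sU$ be the open subscheme on which $f$ is invertible, and let $u_0\in\sY(F)$ be the point with $x=0$ and $z=(1,0,\dots,0)$.
\end{defn}

We write $f$ also for $\R_{F/k}(f)$. By Lemma \ref{Ga}, the classification in rank $1$ applies to $G_a$. It says the following; see \cite[Thm.~6.1.1, \S\S9.1--9.2]{CGP15} and \cite[\S3.1]{CP16} for type $A_1$, and \cite[Thm.~9.8.6]{CGP15} and \cite[Lems.~3.7, 3.9, 3.10]{BRSS24} for type $BC_1$.
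\begin{itemize}
\item[(M3)] There are a finite purely inseparable extension $K/k$ and a homomorphism $\iota:G_a\to\R_{K/k}(\SL_2)$ which induces the reductive quotient of $(G_a)_{\bar k}$, embeds $C_a$ in the diagonal subgroup, and takes $U_{\pm a}$ into the upper and lower unitriangular subgroups. If $\Char(k)\neq2$ then $\iota$ is an isomorphism. If $\Char(k)=2$ then there are a datum $(K/k,V^{(2)},V')$ and an isomorphism $U_a\cong\R_{F/k}(\sU)$ under which $\iota(u)=\left(\begin{smallmatrix}1&f(u)\\0&1\end{smallmatrix}\right)$.
\end{itemize}
We fix such a choice for each $a$; there is no need for $K$ to be minimal. We use $\iota$ to regard $C_a$ as a subgroup of $\R_{K/k}(\Gm)$, via the top left entry. If $\Char(k)=2$ put $Y_a=\R_{F/k}(\sY)$. Otherwise put $Y_a=\R_{K/k}(\Gm)\subset U_a$, and take $f=\mathrm{id}$ and $u_0=1$.

\begin{example}\label{BCdata}
By \cite[Prop.~3.12]{BRSS24}, the pseudo-split absolutely pseudo-simple groups of minimal type with root system $BC_n$ are the derived groups of the groups built in \cite[Defn.~3.3]{BRSS24} from a datum with $V^{(2)}\neq0$, together with a further family when $n=2$. The latter depends also on a proper subspace $V''\subset K$ over $K_0:=k\langle V^{(2)}\oplus V'\rangle$ with $k\langle V''\rangle=K$, where $k\langle\,\cdot\,\rangle$ is the field generated by ratios. We may assume $1\in V''$. All these groups have reductive quotient $\Sp_{2n}$, and we may take for $\iota$ the restriction of $i_G$. The multipliable simple root $a_n$ has datum $(K/k,V^{(2)},V')$. The other simple roots have datum $(K/k,0,K)$, or $(K/k,0,V'')$ in the further family.
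\end{example}

\begin{lemma}\label{ha}
Let $a\in\Delta$.
\begin{enumerate}
\item The map $f$ restricts to a morphism $h_a:Y_a\to C_a$. There are a representative $n_a\in G_a(k)$ of the reflection in $a$ and morphisms $v^\pm:Y_a\to U_{\pm a}$ such that $un_a=v^-(u)h_a(u)v^+(u)$.
\item The group $C_a$ is generated by $h_a(Y_a)$, and $C=\prod_{a\in\Delta}C_a$.
\item For any covering $p:E\to G$, the morphism $h_a$ lifts to a morphism $Y_a\to C_E$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i). The unipotent radical of $(G_a)_{\bar k}$ is the product of its intersections with $U_{-a}$, $C_a$ and $U_a$ \cite[Prop.~2.1.12]{CGP15}. So the big cell of $(G_a)_{\bar k}$ is the preimage of that of $\SL_2$. In other words, the big cell of $G_a$ is the locus where the top left entry of $\iota$ is invertible. Let $n_a\in G_a(k)$ represent the reflection. Then $\iota(n_a)$ is antidiagonal, so the top left entry of $\iota(un_a)$ is $\beta f(u)$ for some $\beta\in K^\times$. Hence $un_a$ lies in the big cell for $u\in Y_a$, and its $C_a$-component is $\beta f(u)$. Taking $u=u_0$ shows that $\beta\in C_a(k)$. Now replace $n_a$ by $n_a\beta^{-1}$.

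(ii). Write $U^-=U'\rtimes U_{-a}$, where $U'$ is generated by the root groups of the negative roots not proportional to $a$; it is normalised by $n_a$. Take $u'\in U'$ and $v\in U_{-a}$, and suppose that $u:={}^{n_a}v$ lies in $Y_a$. For $c\in C$ and $u^+\in U^+$, part (i) gives
\begin{equation}\label{na}
n_a\cdot(u'v)\,c\,u^+=\bigl({}^{n_a}u'\,v^-(u)\bigr)\cdot\bigl(h_a(u)c\bigr)\cdot\bigl(c^{-1}v^+(u)c\,u^+\bigr).
\end{equation}
Let $C'$ be generated by all the $h_a(Y_a)$. By \eqref{na}, the closure of $U^-C'U^+$ is stable under left multiplication by each $n_a$. It is also stable under $U^-$, hence under all the root groups, and these generate $G$. So $U^-C'U^+$ is dense and $C'=C$. Lemma \ref{Ga} now gives both claims.

(iii). Let $n\in E(k)$ represent the reflection in $a$, so that $p(n)\in n_aC(k)$. For $u\in Y_a$ the element $un$ lies in \eqref{cell}; let $c(u)$ be its $C_E$-component. Then $u\mapsto c(u)c(u_0)^{-1}$ lifts $h_a$.
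\end{proof}

\section{Definition of \texorpdfstring{$\hG$}{the universal covering}}\label{defn}

\subsection{The Cartan subgroup}\label{cartan}
Fix $a\in\Delta$. If $\Char(k)\neq2$ then $h_a$ is an isomorphism, and we put $\hC_a=C_a$. Suppose that $\Char(k)=2$, and take the datum attached to $a$. We work over $F$. For an $F$-algebra $R$ put $K_R=K\otimes_FR$, and note that the square of any element of $K_R$ lies in $R$.

\begin{defn}\label{W}
Let $\sW$ be the $F$-group whose $R$-points are the triples $(\sigma,\mu,\tau)$, under addition, in which $\sigma$ is a symmetric $m\times m$ matrix over $K_R$, $\mu$ is an $m\times r$ matrix over $R$, $\tau$ is a symmetric $r\times r$ matrix over $R$, and
\begin{align}
\sigma_{ii}+\sum_se_s\mu_{is}&=\sum_jq_j\sigma_{ij}^2&&(1\leq i\leq m),\label{eq1}\\
\tau_{ss}&=\sum_iq_i^2\mu_{is}^2+\sum_te_t^2\tau_{st}^2&&(1\leq s\leq r).\label{eq2}
\end{align}
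Define $w:\sY\to\sW$ by sending $u=(x,z)$ to the triple
\[
\sigma_{ij}=\frac{x_ix_j}{f(u)},\qquad\mu_{is}=\frac{x_i^2z_s}{f(u)^2},\qquad\tau_{st}=\frac{z_sz_t}{f(u)^2}.
\]
\end{defn}

For this triple, \eqref{eq1} and \eqref{eq2} are the formulas for $f(u)$ and $f(u)^2$, multiplied by $x_i^2/f(u)^2$ and $z_s^2/f(u)^4$ respectively. So $w$ does take values in $\sW$.

Put $\ell=m+r$. For $1\leq i\leq m$ let $\sA_i\subset\sY$ be defined by $x_1=\dots=x_{i-1}=0$ and $x_i=1$. For $1\leq s\leq r$ let $\sA_{m+s}\subset\sY$ be defined by $x=0$, $z_1=\dots=z_{s-1}=0$ and $z_s=1$. Each of these is a non-empty open subscheme of an affine space. Put $\sA=\sA_1\times\dots\times\sA_\ell$.

\begin{lemma}\label{chart}
The map $\sA\to\sW$; $(u_1,\dots,u_\ell)\mapsto\sum w(u_i)$ is an open immersion. In particular, $\sW$ is smooth of dimension $[K:F]\binom m2+mr+\binom r2$.
\end{lemma}
\begin{proof}
For $0\leq i\leq m$ let $\sW_i\subseteq\sW$ be the subgroup on which the first $i$ rows of $\sigma$ and $\mu$ vanish. Let $\sW_{m+s}\subseteq\sW_m$ be the subgroup on which the first $s$ rows of $\tau$ vanish. Then $\sW_0=\sW$, $\sW_\ell=0$ and $w(\sA_i)\subseteq\sW_{i-1}$. It is enough to show that each map
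\[
\sA_i\times\sW_i\to\sW_{i-1};\qquad(u,w')\mapsto w(u)+w'
\]
is an open immersion.

Let $i\leq m$. The entry $\sigma_{ii}$ of $w(u)+w'$ is the unit $1/f(u)$. Conversely, take an $R$-point $(\sigma,\mu,\tau)$ of $\sW_{i-1}$ with $\sigma_{ii}$ invertible. If $u=(x,z)\in\sA_i(R)$ and $w(u)$ has the same $i$th rows of $\sigma$ and $\mu$ as this point, then necessarily
\[
x_j=\sigma_{ij}/\sigma_{ii}\in K_R,\qquad z_s=\mu_{is}/\sigma_{ii}^2\in R .
\]
With $u$ so defined, \eqref{eq1} gives $f(u)=1/\sigma_{ii}$. Hence $u$ does lie in $\sA_i(R)$, and $w(u)$ does have the required rows. So our map is an isomorphism onto the locus where $\sigma_{ii}$ is invertible.

For $i=m+s$ argue in the same way with $\tau_{ss}$. Here one takes $x=0$ and $z_t=\tau_{st}/\tau_{ss}$, and \eqref{eq2} gives $f(u)^2=1/\tau_{ss}$.
\end{proof}

Let $\dd:K\to\Omega^1_{K/F}$ be the universal derivation. Its kernel is $F$, because $K^2\subseteq F$. Hence $y\mapsto\dd y/y$ is a homomorphism from $\R_{K/F}(\Gm)$ to the vector group of the $F$-space $\Omega^1_{K/F}$, with kernel $\Gm$. Define an $F$-linear map on triples by
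\begin{equation}\label{delta}
\delta(\sigma,\mu,\tau)=\sum_i\sigma_{ii}\,\dd q_i+\sum_s\Bigl(\sum_iq_i\mu_{is}+\sum_te_t\tau_{st}\Bigr)\dd e_s .
\end{equation}
For $w(u)$ the expression in brackets is $z_s/f(u)$. Since $\dd f(u)=\sum x_i^2\,\dd q_i+\sum z_s\,\dd e_s$, we get $\delta(w(u))=\dd f(u)/f(u)$.

\begin{defn}\label{Chat}
Let $\sW^\circ$ be the identity component of $\sW$, and put
\[
\Gamma=\{(y,\omega)\in\R_{K/F}(\Gm)\times\sW^\circ\mid\dd y/y=\delta(\omega)\},\qquad\sZ=\sW^\circ\cap\ker\delta .
\]
Thus $\sZ$ is the kernel of the first projection of $\Gamma$. Let $\sN$ be the largest smooth connected $F$-subgroup of $\sZ$, and put
\[
\hC_a=\R_{F/k}(\Gamma/\sN),\qquad\Pi_a=\R_{F/k}(\sZ/\sN).
\]
\end{defn}

Let $\rho_a:\hC_a\to\R_{K/k}(\Gm)$ be induced by the first projection. The morphism
\[
\gamma:\sY\to\Gamma;\qquad u\mapsto\bigl(f(u),\,w(u)-w(u_0)\bigr)
\]
induces a morphism $\hat h_a:Y_a\to\hC_a$ with $\rho_a\circ\hat h_a=h_a$. If $\Char(k)\neq2$ we put $\rho_a=\mathrm{id}$, $\hat h_a=h_a$ and $\Pi_a=1$.

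\begin{prop}\label{univC}
\begin{enumerate}
\item The group $\hC_a$ is smooth, connected and commutative, and $\rho_a$ maps it onto $C_a$. The kernel of $\rho_a$ is $\Pi_a$, which is thin, unipotent and killed by $2$.
\item Let $p:C'\to C$ be a homomorphism of smooth connected commutative $k$-groups with thin kernel. If $h_a$ lifts to a morphism $h':Y_a\to C'$, then $\rho_a$ lifts to a homomorphism $\hC_a\to C'$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose $\Char(k)=2$. The projection $\Gamma\to\sW^\circ$ has kernel $\Gm$, and $\gamma(\lambda u_0)=(\lambda,0)$ for $\lambda\in\Gm$. So Lemma \ref{chart} shows that
\begin{equation}\label{open}
\Gm\times\sA\to\Gamma;\qquad(\lambda,u_1,\dots,u_\ell)\mapsto\gamma(\lambda u_0)\gamma(u_1)\cdots\gamma(u_\ell)
\end{equation}
is an isomorphism onto the preimage of a dense open subscheme of $\sW^\circ$. Therefore $\Gamma$ is an extension of $\sW^\circ$ by $\Gm$, and is smooth and connected. It follows that $\Gamma':=\R_{F/k}(\Gamma)$ is smooth and connected, with $\R_{F/k}(\Gm\times\sA)$ as a dense open subscheme. Also $\hC_a$ is the quotient of $\Gamma'$ by the smooth connected subgroup $\R_{F/k}(\sN)$.

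In particular, $\hC_a$ is generated by $\hat h_a(Y_a)$, so $\rho_a$ has image $C_a$ by Lemma \ref{ha}(ii). Its kernel is $\Pi_a$. The $F$-group $\sZ/\sN$ is thin, by the maximality of $\sN$, and it is killed by $2$. So $\Pi_a$ is killed by $2$, and $\Pi_a(k_s)=(\sZ/\sN)(F\otimes_kk_s)$ is finite. Finally $\Pi_a$ is a subgroup of the unipotent group $\R_{F/k}(\sW^\circ/\sN)$. This proves (i).

For (ii), the formula
\[
\theta(\lambda,u_1,\dots,u_\ell)=h'(\lambda u_0)h'(u_1)\cdots h'(u_\ell)
\]
defines a rational map $\theta:\Gamma'\dashrightarrow C'$ which lifts the homomorphism $\Gamma'\to C$. The rational map $(g,g')\mapsto\theta(g)\theta(g')\theta(gg')^{-1}$ takes values in $\ker p$, so by Lemma \ref{rigid} it is a constant $\zeta$. Then $\zeta^{-1}\theta$ extends to a homomorphism $\Gamma'\to C'$. This sends $\R_{F/k}(\sN)$ into $\ker p$, hence kills it, and so it factors through $\hC_a$.

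If $\Char(k)\neq2$ then (i) is trivial, and (ii) follows by the same argument with $\theta=h'\circ h_a^{-1}$.
\end{proof}

\subsection{The group}
Put $\hC=\prod_{a\in\Delta}\hC_a$ and $\Pi=\Pi(G)=\prod_{a\in\Delta}\Pi_a$. By Lemma \ref{ha}(ii), the maps $\rho_a$ combine to give a surjection $\rho:\hC\to C$ with kernel $\Pi$.

\begin{prop}\label{exist}
There is a smooth connected central extension $\pi:\hG\to G$ such that $\pi^{-1}(C)\to C$ is isomorphic to $\rho:\hC\to C$. In particular $\ker\pi=\Pi$.
\end{prop}
\begin{proof}
Let $\hC$ act on $U^-$ through $\rho$. Put $P=U^-\rtimes\hC$ and $\hO=P\times U^+$. The group $P$ acts on the variety $\hO$ by left multiplication on the first factor, and we denote this action by a dot. The subgroup $\Pi$ is central in $P$, and $\hO\to\Omega$ is a $\Pi$-torsor.

Let $X$ be a variety and $g:X\to G$ a morphism. By a \emph{lift} of $g$ we mean a $\Pi$-equivariant rational map $X\times\hO\dashrightarrow\hO$, defined on the preimage of a dense open subset of $X\times\Omega$, which lies over $(x,\omega)\mapsto g(x)\omega$. Composing lifts of two morphisms gives a lift of their product. An equivariant map of torsors is an isomorphism, so a lift of a point of $G(k)$ is birational, and its inverse is a lift of the inverse point.

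The action of $P$ gives a lift of $U^-\to G$. Each $n_a$ has a lift: in \eqref{na}, take $c\in\hC$ and replace $h_a(u)$ by $\hat h_a(u)$. Now $U^+$ is the conjugate of $U^-$ by a product of the $n_a$. Hence $U^+\to G$ has a lift $\Lambda$, and we define a rational composition law on $\hO$ by
\[
(b,u^+)*y=b\cdot\Lambda(u^+,y)\qquad(b\in P,\ u^+\in U^+,\ y\in\hO).
\]
This law lies over the multiplication of $G$, and it satisfies
\begin{equation}\label{equiv}
(c\cdot x)*y=c\cdot(x*y),\qquad x*(z\cdot y)=z\cdot(x*y)\qquad(c\in\hC,\ z\in\Pi).
\end{equation}
Thus $(x,y)\mapsto(x,x*y)$ and $(x,y)\mapsto(x*y,y)$ are maps of $\Pi\times\Pi$-torsors, equivariant for automorphisms of $\Pi\times\Pi$, over birational maps of $\Omega\times\Omega$. So they are birational.

The products $(x*y)*v$ and $x*(y*v)$ have the same image in $G$. They therefore differ by a rational map $\hO^3\dashrightarrow\Pi$, which by Lemma \ref{rigid} is a constant $\zeta$. One can pass from $((x*y)*v)*t$ to $x*(y*(v*t))$ by either two or three rebracketings. By \eqref{equiv} this gives $\zeta^2=\zeta^3$, so $\zeta=1$. Hence $*$ is a birational group law.

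By Weil's theorem \cite[\S5.1, Thm.~5]{BLR90}, there is a smooth connected group scheme $\hG$ of finite type which has a dense open subscheme $X$ in common with $\hO$, and whose multiplication restricts to $*$. The map $X\to G$ extends to a surjective homomorphism $\pi:\hG\to G$.

It remains to find the kernel. By \eqref{equiv}, the rational map $(c,x)\mapsto(c\cdot x)x^{-1}$ from $\hC\times\hG$ to $\hG$ is unchanged by right translation of $x$. So it is a function of $c$ alone. It is generically multiplicative, and so defines a homomorphism $j:\hC\to\hG$ with $\pi j=\rho$. The identity $j(c)x=c\cdot x$ holds on the whole of the reduced open subscheme of $\hC\times X$ where $c\cdot x\in X$.

Let $R$ be a $k$-algebra. A fibrewise dense open subscheme of $X_R$ has points over a faithfully flat extension of $R$, so in what follows we may choose points of $X$ in general position. If $c\in\hC(R)$ and $j(c)=1$, then $c\cdot x=x$ for some $x$, so $c=1$. If $g\in(\ker\pi)(R)$, choose $x\in X$ with $gx\in X$. These two points have the same image in $\Omega$, so $gx=z\cdot x=j(z)x$ for some $z\in\Pi$. Hence $\ker\pi=j(\Pi)$. It follows that $\hG$ is affine and that $\pi^{-1}(C)=j(\hC)$. Finally, for $z\in\Pi(R)$ and general $x,y$, we have $xj(z)y=j(z)xy$ by \eqref{equiv}. So $j(z)$ centralises a fibrewise dense open subscheme of $\hG_R$, and is therefore central.
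\end{proof}

\begin{theorem}\label{main}
Let $G$ be pseudo-split, pseudo-semisimple, simply connected and of minimal type. Then $\hG$ is pseudo-semisimple, every covering of $\hG$ is an isomorphism, and $\pi:\hG\to G$ is a universal covering. The group $\hG$ has the same root groups as $G$, it has Cartan subgroup $\prod_{a\in\Delta}\hC_a$, and
\[
\ker\pi=\CC_{\hG}=\prod_{a\in\Delta}\Pi_a .
\]
\end{theorem}
\begin{proof}
By Lemma \ref{cover}(i), $\hG$ is pseudo-reductive. Its root groups and Cartan subgroup are given by \eqref{cell}. Since $\Pi$ is central and unipotent, and $G$ has no non-trivial central unipotent subgroup, we have $\Pi=\CC_{\hG}$.

Lemma \ref{ha}(iii) and Proposition \ref{univC}(ii) show that for any covering $E\to G$, the map $\rho$ lifts to a homomorphism $\theta_E:\hC\to C_E$. Also, by Lemma \ref{rigid}, the only endomorphism of $\hC$ over $C$ is the identity.

First take $E=\D(\hG)$, which is perfect by \cite[Prop.~1.2.6]{CGP15} and so is a covering of $G$. Then $C_E\subseteq\hC$ and $\theta_E$ must be the identity. Thus $E$ contains $\Pi$, and $E=\hG$.

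Now let $p:E\to\hG$ be a covering. By Lemma \ref{cover}(ii), $E$ is a covering of $G$, and $p\circ\theta_E$ is the identity. Hence $C_E\cong\hC\times\ker p$. Since $C_E$ is smooth and connected, so is the thin group $\ker p$, and therefore $\ker p=1$. Lemma \ref{cover}(iii) completes the proof.
\end{proof}

\begin{remarks}\label{rems}
(i). Each step of Definition \ref{Chat}, including the formation of $\sN$, commutes with separable algebraic extension of $k$. Hence the proof of Theorem \ref{main} shows that $\hG$ remains universal after such an extension.

(ii). The idea that Clifford groups give rise to non-trivial coverings is due to \cite[App.~B]{CP16}. Definition \ref{W} was suggested by this, and by Wall's parametrisation of isometries by bilinear forms \cite{Wal59}. Building a central extension of $G$ from one of $C$ is in the spirit of Matsumoto \cite{Mat69}, and birational group laws are used in \cite[Ch.~9]{CGP15} to construct the groups of Example \ref{BCdata}.
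\end{remarks}

\section{Classification}\label{class}
We begin with arbitrary groups over an arbitrary field $k$.

\begin{theorem}\label{universal}
Every pseudo-semisimple $k$-group $H$ has a universal covering $\widehat H$, whose formation commutes with separable algebraic extension of $k$. The group $G=\widehat H/\CC_{\widehat H}$ is simply connected and of minimal type, and $\widehat H$ is also its universal covering. If $H$ is pseudo-split then $\widehat H$ is the group $\hG$ of Theorem \ref{main}.
\end{theorem}
\begin{proof}
Suppose first that $H$ is pseudo-split. Let $\widetilde H\to H$ be a simply connected covering, as in (M2), and put $G=\widetilde H/\CC_{\widetilde H}$. By (M1), Theorem \ref{main} applies to $G$, and $\widetilde H\to G$ is a covering. By Lemma \ref{cover} we get coverings $\hG\to\widetilde H\to H$, and the composite is universal.

In general, $H$ is pseudo-split over a finite Galois extension $k'/k$. The universal covering of $H_{k'}$ is unique up to unique isomorphism, so it descends to a covering $\widehat H\to H$. Any covering of $\widehat H$ becomes an isomorphism over $k'$, so is one already. Thus $\widehat H$ is universal by Lemma \ref{cover}(iii). The remaining claims can be checked after extension to $k'$, using Remark \ref{rems}(i).
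\end{proof}

We now write $\hG$ for the universal covering whether or not $G$ is pseudo-split. The groups $G$ in the next theorem are among those classified in \cite{CP16}.

\begin{theorem}\label{structure}
Let $G$ be a simply connected pseudo-semisimple $k$-group of minimal type, and let $\hC$ be a Cartan subgroup of $\hG$. Let $B$ be a commutative pseudo-reductive $k$-group which acts on $\hG$ and centralises $\hC$. Let $\phi:\hC\to B$ be a homomorphism such that $\phi(c)$ acts as conjugation by $c$. Then
\begin{equation}\label{pres}
(\hG\rtimes B)\big/\{(c^{-1},\phi(c))\mid c\in\hC\}
\end{equation}
is pseudo-reductive. Every pseudo-reductive $k$-group $H$ is of this form, with $B$ any given Cartan subgroup of $H$, and $G$ is determined by $H$ up to isomorphism.
\end{theorem}
\begin{proof}
The first claim is a case of \cite[Prop.~1.4.3]{CGP15}. If $H$ is the group \eqref{pres} then $\hG\to\D(H)$ is a covering. So $\hG$ is the universal covering of $\D(H)$, and this determines $G=\hG/\CC_{\hG}$.

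Now let $H$ be pseudo-reductive with Cartan subgroup $B$. By \cite[\S1.2]{CGP15}, $B$ is commutative and pseudo-reductive, $\D(H)$ is pseudo-semisimple with Cartan subgroup $B\cap\D(H)$, and $H=\D(H)B$. Let $\pi:\hG\to\D(H)$ be the universal covering, with $G$ as in Theorem \ref{universal}. Put $\hC=\pi^{-1}(B\cap\D(H))$ and $\phi=\pi|_{\hC}$.

We claim that the conjugation action of $B$ lifts uniquely to $\hG$. Uniqueness follows from Lemma \ref{rigid}, so by Galois descent we may assume $k=k_s$. Each $b\in B(k)$ induces an automorphism of $\D(H)$, which lifts uniquely to an automorphism $\hat b$ of $\hG$. By Lemma \ref{rigid}, $\hat b$ is trivial on $\hC$. So on the big cell $\hO$ of $\hG$ it is given by
\[
(u^-,c,u^+)\mapsto({}^bu^-,c,{}^bu^+),
\]
which is a morphism in $b$ as well. The translates $g\hO$ with $g\in\hO(k)$ cover $\hG$. The morphisms $B\times g\hO\to\hG$; $(b,g\omega)\mapsto\hat b(g)\hat b(\omega)$ agree on the $k$-points of overlaps, so they glue. By density of $k$-points the result is an action, and the claim is proved.

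This action centralises $\hC$, and by uniqueness of lifts $\phi(c)$ acts as conjugation by $c$. The homomorphism $\hG\rtimes B\to H$; $(g,b)\mapsto\pi(g)b$ is surjective, with kernel as in \eqref{pres}.
\end{proof}

For non-reduced root systems we can also decide when two groups are isomorphic.

\begin{theorem}\label{BCn}
Let $k$ be imperfect of characteristic $2$ and let $n\geq1$. The pseudo-split absolutely pseudo-simple $k$-groups with root system $BC_n$ are exactly the groups $\hG/S$, where
\begin{enumerate}
\item $G$ is one of the groups of Example \ref{BCdata} of rank $n$; and
\item $S$ is a $k$-subgroup of $\Pi(G)$ such that $\Pi(G)/S$ is thin.
\end{enumerate}
The group $\hG/S$ determines $G$ up to isomorphism, and for fixed $G$ we have $\hG/S\cong\hG/S'$ if and only if $S=S'$. The group $\hG/S$ is of minimal type if and only if $S=\Pi(G)$.
\end{theorem}
\begin{proof}
Let $H$ be pseudo-split and absolutely pseudo-simple with root system $BC_n$. By (M1), $G=H/\CC_H$ is as in (i), and $H\to G$ is a covering. By Theorem \ref{main} and Lemma \ref{cover}, $H\cong\hG/S$ with $S$ as in (ii).

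Conversely, such a quotient $H=\hG/S$ is a covering of $G$ by Lemma \ref{cover}(i). It is pseudo-split and pseudo-semisimple with the irreducible root system $BC_n$, so it is absolutely pseudo-simple \cite[\S3.1]{CGP15}. Also $\CC_H=\Pi(G)/S$, since this subgroup is central and unipotent with quotient $G$. This recovers $G$ from $H$ and proves the last sentence of the theorem.

An isomorphism $\hG/S\to\hG/S'$ lifts to an automorphism $\psi$ of $\hG$ with $\psi(S)=S'$. We show that $\psi$ is trivial on $\Pi(G)$. Inner automorphisms have this property, so by conjugacy of split maximal tori \cite[Thm.~C.2.3]{CGP15} we may assume that $\psi$ preserves the maximal torus of $\hC$ and the base $\Delta$. The base has no non-trivial symmetry, so the automorphism induced on $G$ is trivial on $T$. Since $i_G$ is functorial in automorphisms and embeds $C$ in $\R_{K/k}(T_K)$, that automorphism is trivial on $C$. By Lemma \ref{rigid}, $\psi$ is trivial on $\hC$, which contains $\Pi(G)$.
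\end{proof}

\begin{remarks}
(i). The same proof classifies the simply connected pseudo-split absolutely pseudo-simple groups of types $A_1$, $B_n$ and $C_n$, starting from the groups of minimal type listed in \cite[\S3.1, Thm.~3.4.1]{CP16}.

(ii). A normal unipotent subgroup scheme acts trivially on every irreducible module. So the irreducible modules of $\hG/S$ are those of $G$, and their dimensions are given by the results of \cite[\S4]{BRSS24}. This reduction is also used in \cite{BS24}.
\end{remarks}

\section{Calculation of \texorpdfstring{$\Pi(G)$}{the kernel}}\label{calc}
Let $\Char(k)=2$ and keep the notation of \S\ref{cartan}. The one ingredient of $\hC_a$ not given by a formula is $\sN$, and it can be found by linear algebra.

Let $M$ be the $F$-vector space of all triples $(\sigma,\mu,\tau)$ as in Definition \ref{W}, with $R=F$ and without the equations. Write \eqref{eq1} and \eqref{eq2} together as $L(\omega)=Q(\omega)$, where $L,Q:M\to K^m\oplus F^r$ are the left- and right-hand sides. Then $L$ is linear, while $Q$ is additive and satisfies $Q(\lambda\omega)=\lambda^2Q(\omega)$. Define a descending chain of $F$-subspaces by
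\[
M_0=\ker\delta,\qquad M_{i+1}=\{\omega\in M_i\mid Q(\omega)\in L(M_i)\},
\]
and let $M_\infty$ be its stable value.

\begin{prop}\label{algo}
The group $\sW\cap\underline{M_\infty}$ is smooth, with identity component $\sN$. Consequently
\[
\dim\hC_a=[F:k]\Bigl(1+[K:F]\tbinom m2+mr+\tbinom r2-\dim_F(M_\infty\cap\ker L)\Bigr).
\]
\end{prop}
\begin{proof}
The group $\sW\cap\underline{M_\infty}$ is the kernel of $L-Q:\underline{M_\infty}\to\underline{L(M_\infty)}$. This map has surjective differential $L$, so its kernel is smooth of dimension $\dim_F(M_\infty\cap\ker L)$. By Galois descent, the formation of the $M_i$ commutes with extension to a separable closure $F_s$. An $F_s$-point of $\sW$ lying in $M_i\otimes F_s$ satisfies $Q(\omega)=L(\omega)$, so it lies in $M_{i+1}\otimes F_s$. Hence $\sW\cap\underline{M_\infty}$ contains every smooth subgroup of $\sW\cap\ker\delta$. The formula follows from Lemma \ref{chart}.
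\end{proof}

In the two extreme cases there is a closed answer. Put $V_0=FV^{(2)}+V'$, and let $\al$ be the Frobenius kernel of $\Ga$.

\begin{prop}\label{extreme}
\begin{enumerate}
\item If $V_0=K$ then $\Pi_a=1$.
\item If $\dd q_1,\dots,\dd q_m,\dd e_2,\dots,\dd e_r$ are linearly independent over $K$, then $\Pi_a\cong\R_{K/k}(\al)^{\binom m2}$.
\end{enumerate}
\end{prop}
\begin{proof}
(i). Let $u\in\sY(F)$. Differentiating $\lambda\mapsto\gamma(u+\lambda u_0)\gamma(u)^{-1}$ at $0$ shows that the image of $\Lie(\Gamma)$ in $\Lie(\R_{K/F}(\Gm))=K$ contains $1/f(u)$. It therefore contains $f(u)$, as $f(u)^2\in F$. These elements span $V_0=K$. So $\sZ$ is smooth and $\Gamma/\sN\to\R_{K/F}(\Gm)$ is an \'etale isogeny.

Over $\bar F$, the homomorphism $f$ is the composite of $(x,z)\mapsto(x_1^2,\dots,x_m^2,z)$ with a linear surjection. Both maps are surjective with connected kernel. Thus $f:\sY\to\R_{K/F}(\Gm)$ is open and surjective with geometrically connected fibres, and the pull-back of our isogeny to $\sY$ is a connected \'etale cover. It has the section given by $\gamma$, so it has degree $1$.

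(ii). Take an $R$-point of $\sZ$. The hypothesis implies that the $q_i$ and all the $e_s$ are linearly independent over $F$. By \eqref{delta} we get $\sigma_{ii}=0$ for all $i$, and $\mu_{is}=\tau_{st}=0$ for $s\geq2$. Then \eqref{eq1} reads $\mu_{i1}=\sum_jq_j\sigma_{ij}^2$, which forces $\mu_{i1}=0$ and $\sigma_{ij}^2=0$. The additive function $\sum q_i^2\sigma_{ii}^2+\sum e_s^2\tau_{ss}$ equals $1$ on $w(\sY)$, so by \eqref{open} it vanishes on $\sW^\circ$. Hence $\tau_{11}=0$.

Conversely, the triples $(\sigma,0,0)$ with $\sigma_{ii}=0$ and $\sigma_{ij}^2=0$ form a connected subgroup of $\sW\cap\ker\delta$. So $\sZ\cong\R_{K/F}(\al)^{\binom m2}$. This group has no non-trivial $F_s$-point, so $\sN=1$.
\end{proof}

Now let $G$ be as in Example \ref{BCdata}. By Proposition \ref{extreme}(i), the simple roots with datum $(K/k,0,K)$ contribute nothing. So $\Pi(G)=\Pi_{a_n}$, except in the further family in rank $2$, where $\Pi(G)=\Pi_{a_1}\times\Pi_{a_2}$.

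\begin{cor}\label{grass}
Let $G$ be as in Example \ref{BCdata}, and not in the further family. Suppose that $K^2\subseteq k$ and that the datum of $a_n$ satisfies the hypothesis of Proposition \ref{extreme}(ii). Then the isomorphism classes of absolutely pseudo-simple groups $H$ with $H/\CC_H\cong G$ correspond bijectively to the $K$-subspaces $J$ of $K^{\binom m2}$, and
\[
\dim H=\dim G+([K:k]-1)\bigl(\tbinom m2-\dim_KJ\bigr).
\]
\end{cor}
\begin{proof}
For a $K$-space $J$, let $\Pi_J$ be the Weil restriction to $k$ of the Frobenius kernel of $\underline J$. It has Lie algebra $J$, dimension $([K:k]-1)\dim_KJ$, and no non-trivial $k_s$-point. We have $\Pi(G)=\Pi_{J_0}$ with $J_0=K^{\binom m2}$. For $J\subseteq J_0$ the quotient $\Pi(G)/\Pi_J\cong\Pi_{J_0/J}$ is thin. By Theorem \ref{BCn}, it remains to show that any $S$ with $\Pi(G)/S$ thin is of the form $\Pi_J$.

Let $t_0=1,t_1,\dots,t_d$ be a $k$-basis of $K$. Then $\R_{K/k}(\al)$ is given by $\sum t_i^2x_i^2=0$. Its quotient by $\al$ is given by $y+\sum_{i>0}t_i^2x_i^2=0$, and so is isomorphic to $\Ga^d$. If $0\neq v\in\Lie(S)$ then $S$ contains the height $1$ subgroup $\al v$. The quotient $\Pi_{Kv}/\al v$ is smooth and connected, so it maps trivially to $\Pi(G)/S$. Hence $J=\Lie(S)$ is a $K$-subspace and $\Pi_J\subseteq S$. For a complement $J'$ to $J$ we have $S=\Pi_J\times(S\cap\Pi_{J'})$. The second factor has zero Lie algebra and no non-trivial $k_s$-point, so it is trivial.
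\end{proof}

For instance, suppose $[k:k^2]\geq8$. Take $K=k(q_1,q_2,q_3)$ of degree $8$ with $q_i^2\in k$, and put $V^{(2)}=\sum K^2q_i$ and $V'=k$. Then in every rank there are infinitely many pairwise non-isomorphic groups $H$ with the same quotient $H/\CC_H$.

We end with the smallest degree of imperfection for which groups not of minimal type occur in type $BC_n$.

\begin{cor}
Suppose $[k:k^2]\leq4$ and let $G$ be as in Example \ref{BCdata}. Then $\Pi(G)=1$ unless
\[
[k:k^2]=4,\qquad k\subseteq K^2,\qquad\dim_{K^2}V^{(2)}=2,\qquad\dim_{K^2}V'=1 .
\]
In that case $\Pi(G)\cong\R_{K/k}(\al)$. If moreover $K^2=k$, then up to isomorphism $G$ and $\hG$ are the only absolutely pseudo-simple groups $H$ with $H/\CC_H\cong G$.
\end{cor}
\begin{proof}
We have $[K:F]\leq[K:K^2]=[k:k^2]\leq4$. Also $V_0\neq F$, since $F\subseteq V'$ and $V^{(2)}\neq0$. Thus $[K:K_0]\leq2$. A proper non-zero $K_0$-subspace of $K$ is then a line, whose ratios do not generate $K$. So the further family does not occur, and $\Pi(G)=\Pi_{a_n}$.

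If $V_0=K$ then Proposition \ref{extreme}(i) applies. Otherwise $[K:F]=4$, so $F=K^2$ and $m+r=\dim_FV_0$ is $2$ or $3$. For $y\in K\setminus F$ we have $F(y)=F+Fy$. It follows that the hypothesis of Proposition \ref{extreme}(ii) holds, and $\binom m2$ is non-zero only when $(m,r)=(2,1)$. The last claim follows from Corollary \ref{grass}.
\end{proof}

\end{document}
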